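# On the Syzygies of Higher Secant Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the dualizing sheaf of the punctual Hilbert scheme to decide, in every dimension other than three, which secant varieties of a sufficiently positively embedded smooth variety have linear syzygies.

**Subject Classification:** Primary 14N07; Secondary 13D02, 14C05

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n$, embedded by a complete linear system $|L|$. Let $\sigma_r$ be the closure of the union of the spans of $r$ points of $X$. Its ideal $I_r\subset S=\operatorname{Sym}H^0(L)$ contains no forms of degree at most $r$. One says that $\sigma_r$ satisfies $N_{r+1,p}$ if
$$\operatorname{Tor}^S_i(S/I_r,\mathbb C)_j=0\qquad (i\le p,\ j>i+r).$$
That is, $I_r$ is generated in degree $r+1$ and the next $p-1$ steps of its resolution are linear. We ask how far the following theorem, conjectured by Sidman and Vermeire, extends to higher dimensions.

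**Theorem 1.1** [8]. *If $X$ is a curve of genus $g$ and $\deg L\ge 2g+2r-1+p$, then $\sigma_r$ satisfies $N_{r+1,p}$.* □

The problem is raised in [8, Problem 6.3], and in [7] the expectation of a positive answer is attributed to Eisenbud. Say that a statement holds for *sufficiently positive* $L$ if there is an $L_0$ such that it holds whenever $L\otimes L_0^{-1}$ is nef. Choi, Lacini, Park and Sheridan obtained:

**Theorem 1.2** [7, Theorem B]. *Suppose $n\le2$ or $r\le2$. Then for each $p$, $\sigma_r$ satisfies $N_{r+1,p}$ for sufficiently positive $L$.* □

They reduce this to a vanishing theorem on the Hilbert scheme of $r$ points, which in these cases is smooth. Effective bounds for $r=2$ are given in [14]. In the other direction, catalecticant minors need not cut out $\sigma_r$ when $n\ge4$ and $r$ is large [5], though this does not exclude other equations of degree $r+1$.

We also work on the Hilbert scheme, but concentrate on the subschemes supported at one point. Their dualizing sheaf determines the answer in both directions:

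**Theorem 1.3.** *Let $n,r\ge2$, and if $n=3$ assume $r\le6$. The following are equivalent:*

1. *For each $p$, $\sigma_r$ satisfies $N_{r+1,p}$ for sufficiently positive $L$.*
2. $\lfloor n/2\rfloor\,(r-2)\le r$.

Thus (1) holds exactly for $r\le4$ in dimensions 4 and 5, for $r\le3$ in dimensions 6 and 7, and for $r\le2$ in dimensions at least 8. When (2) fails, $N_{r+1,66}$ fails for every $(2r+80)$-very ample $L$ (Theorem 3.2). When (2) holds, $\sigma_r$ is also projectively normal for sufficiently positive $L$ (Theorem 5.1).

As stated in arXiv:2502.19703, Theorem B of [7] also includes $r=3$ in every dimension. That case is false for $n\ge8$; Example 3.3 gives a short check. Our examples concern only high syzygies, so they do not conflict with the assertions of [7] on normality or on generators. We do not use Theorem 1.2.

One family of cases is not settled here:

**Question 1.4.** *Does (1) hold for threefolds when $r\ge7$?*

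Three of our tools are adapted from earlier work. Lemma 2.1 is a variant of the restriction theorems of [9] and [1]. The equations of the punctual locus in Proposition 3.1 are Haiman's for $n=2$ [11]. The passage from local to global vanishing in Section 5 follows [7].

## 2. Elementary Results

We begin with the obstruction to linear syzygies.

**Lemma 2.1.** *Suppose $\sigma_r$ satisfies $N_{r+1,p}$, and let $\Pi$ be a linear space of dimension $p\ge1$. Then any set of isolated points of $\sigma_r\cap\Pi$ imposes independent conditions on forms of degree $r$.*

*Proof.* Sheafify the minimal resolution of $S/I_r$, restrict it to $\Pi$, and twist by $r$. Call the result $G_\bullet$. The summands of $G_p$ have degree at least $-p$, so $H^i(G_i)=0$ for all $i\ge1$. Hence $H^0(\mathcal O_\Pi(r))\to\mathbb H^0(G_\bullet)$ is surjective.

The homology of $G_\bullet$ is supported on $\sigma_r\cap\Pi$. In the derived category, $G_\bullet$ therefore splits as a direct sum over the connected components of this scheme. The summand at a finite component $T$ has $\mathbb H^0=H^0(\mathcal O_T(r))$. □

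**Terminology.** Put $R=\mathbb C[\mathbb A^n]$, $B_s=(R^{\otimes s})^{\mathfrak S_s}$ and $H=\operatorname{Hilb}^s(\mathbb A^n)$. Let $h:H\to\operatorname{Spec}B_s$ be the Hilbert–Chow morphism. Let $\mathcal V$ be the tautological bundle of algebras, with fiber $\mathcal O_Z$ at $Z$, and let $\mathbb P(\mathcal V)$ be the bundle of lines in $\mathcal V^*$. We write
$$D=\det\mathcal V,\qquad e=(n-1)(s-1).$$
For any smooth $n$-fold $X$, the morphism $X^{[s]}\to X^{(s)}$ and the bundle $\mathcal O^{[s]}$ are étale locally isomorphic, over $X^{(s)}$, to $h$ and $\mathcal V$.

**Lemma 2.2.** *Let $n\ge2$. Suppose that $s\le4$, or $n=2$, or $n=3$ and $s\le6$. Then:*

1. *$H$ is an irreducible Gorenstein variety with rational singularities.*
2. *The fibers of $h$ have dimension at most $e$. In the fiber over $s\cdot0$, the curvilinear schemes form an irreducible set of dimension $e$, and the remaining schemes form a set of smaller dimension.*
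3. $\omega_H\cong D^{2-n}$.

*For $s=5$ and any $n$, the same statements hold on the open set of Gorenstein subschemes.*

*Proof.* For $n=2$, parts 1 and 2 are theorems of Fogarty [10] and Briançon [2]. For $n=3$ and $s\le6$, Hu [13] proves that $H$ is normal and Gorenstein with rational singularities. It is irreducible because it is connected.

In general, $H$ is open in the bundle $\mathcal V^{\oplus n}$ over the stack of algebras of rank $s$. Part 1 therefore passes to the locus in $H$ of schemes which can be embedded in $\mathbb A^3$. This includes all schemes of length at most 4 and all Gorenstein schemes of length 5.

For part 2, embed a punctual scheme in $\mathbb A^2$ or $\mathbb A^3$ by a linear projection. Each remaining coordinate lies in the maximal ideal and contributes $s-1$ parameters. Embedding dimension at most two is then covered by the planar case. In $\mathbb A^3$, the Hilbert functions $(1,3)$, $(1,3,1)$, $(1,3,2)$ and $(1,3,1,1)$ give families of dimension at most $0,5,8$ and $7$ respectively, each less than $2(s-1)$. The other fibers of $h$ are products of punctual ones.

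By part 2, the open set $H_*$ of schemes supported at $s-1$ or more points has complement of codimension at least two. It is the quotient by $\mathfrak S_s$ of the blow-up, along the diagonals, of the corresponding open subset of $(\mathbb A^n)^s$. Let $\Xi$ be the exceptional divisor. Then $D$ pulls back to $\mathcal O(-\Xi)\otimes\operatorname{sgn}$, and $\omega_H$ pulls back to $\mathcal O((n-2)\Xi)\otimes\operatorname{sgn}^n$. This gives part 3. □

Now let $X$ be $\mathbb A^n$ or a smooth projective variety, with a line bundle $L$. On $X^{[s]}$ put
$$E=L^{[s]},\qquad A=\det\mathcal O^{[s]}\otimes\det E=(\det\mathcal O^{[s]})^2\otimes h^*L^{(s)},$$
where $L^{(s)}$ is the descent of $L^{\boxtimes s}$.

A point of the total space of $E^*$ is a pair $(Z,F)$, with $F$ a functional on $H^0(L|_Z)$. For reduced $Z=\{x_1,\dots,x_s\}$ we write $F=\sum t_i\operatorname{ev}_{x_i}$. The determinant of the pairing $(f,g)\mapsto F(fg)$ is a section $\delta$ of $A^{-1}\otimes S^sE$.

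**Lemma 2.3.** *Let $(n,s)$ satisfy the first hypothesis of Lemma 2.2.*

1. *A function on the total space of $E^*$ which vanishes whenever $Z$ is reduced and some $t_i=0$ is divisible by $\delta$.*
2. *If $a\in H^0(A)$, then $\delta a=t_1\cdots t_s\,f(x_1,\dots,x_s)$, where $f$ is a symmetric section of $L^{\boxtimes s}$ vanishing on the diagonals.*
3. *A symmetric section $f$ of $L^{\boxtimes k}$ vanishing on the diagonals, viewed in $S^kH^0(L)$, takes the value $k!\sum_{|J|=k}t_Jf(x_J)$ at $F$. Here $t_J=\prod_{i\in J}t_i$.*

*Proof.* The section $\delta$ does not vanish identically over a Gorenstein $Z$, and the other $Z$ have codimension at least two. So every component of its divisor dominates $X^{[s]}$. Over reduced $Z$, $\delta$ is a unit times $t_1\cdots t_s$. The divisor is therefore reduced, and part 1 follows by normality.

For part 2, trivialize $L$ near $Z$ and obtain $f$ by evaluating $\delta a$ at the trace functional. The trace form of a nonreduced algebra is degenerate, so $f$ vanishes on the diagonals. Part 3 follows by expanding $F^{\otimes k}$. □

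Finally, let $B$ be a Noetherian $\mathbb C$-algebra, $W$ a finite dimensional vector space, and $T=B\otimes\operatorname{Sym}W$. For a finitely generated graded $T$-module $N$, the two usual definitions of regularity agree [3]:
$$\operatorname{reg}N=\max\{i+d: H^i_{T_+}(N)_d\ne0\}=\max\{d-i:\operatorname{Tor}^T_i(N,B)_d\ne0\}.$$

**Lemma 2.4.** *On a projective $B$-scheme, let $W\otimes\mathcal O\to E$ be a surjection onto a bundle of rank $s$, with kernel $M$. Let $\mathcal G$ be a line bundle such that no $\mathcal G\otimes S^lE$ has higher cohomology. Put $N=\bigoplus_lH^0(\mathcal G\otimes S^lE)$. The following are equivalent:*

1. $\operatorname{reg}N\le c$.
2. *$H^q(\mathcal G\otimes\det E^{-1}\otimes S^jE^*)=0$ for $q>j+c$.*
3. *$H^q(\mathcal G\otimes\bigwedge^lM)=0$ for $q>c$ and all $l$.*

*Proof.* Local cohomology along the zero section of $E^*$ identifies the group in 2 with $H^{q+s}_{T_+}(N)_{-s-j}$. The exact sequence
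$$0\to\textstyle\bigwedge^lM\to\bigwedge^lW\otimes\mathcal O\to\bigwedge^{l-1}W\otimes E\to\cdots\to S^lE\to0\tag{2.1}$$
identifies the group in 3 with $\operatorname{Tor}_{l-q}^T(N,B)_l$. □

## 3. The Punctual Locus

In this section we prove that (1) implies (2) in Theorem 1.3.

Let $\mathfrak m\subset R$ be the ideal of the origin, and let $\Lambda$ be the space of lines in $(R/\mathfrak m^s)^*$. The *rank* of $F\in\Lambda$ is the rank of the form $F(fg)$. The kernel of this form defines a Gorenstein scheme $Z(F)$ whose length is the rank. It is the smallest scheme through which $F$ factors. Let $Y_k\subset\Lambda$ be the reduced locus of rank $k$, and let $\mathcal Y$ be the scheme-theoretic fiber of $h$ over $s\cdot0$.

**Proposition 3.1.** *Let $n\ge2$ and $s\le5$.*

1. *$Y_s$ is an integral Gorenstein variety of dimension $n(s-1)$, open in $\mathbb P(\mathcal V|_{\mathcal Y})$. The locus of smaller rank has dimension at most $\dim Y_s-2$.*
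2. *On $Y_s$ we have*
$$D^2\cong\mathcal O(s),\qquad \omega_{\mathcal Y}|_{Y_s}\cong D^{1-n}(-1),\qquad\omega_{Y_s}\cong D^{2-n}(-s-1).$$

*Proof.* Work over the Gorenstein locus of $H$. There the universal family $\mathcal Z$ is Gorenstein of dimension $ns$. At a point $(Z,x)$ of $\mathcal Z$, the pair
$$\bigl(x,\ \operatorname{ev}_x-\tfrac1s\operatorname{tr}\bigr)$$
defines a section of $\mathcal O^n\oplus(\mathcal V/\mathcal O)^*$.

Since power sums generate $B_s$, the fiber $\mathcal Y$ is defined by the equations $\operatorname{tr}f=sf(0)$ for $f\in R$. These equations make evaluation at $0$ factor through $\mathcal V$. Hence the zero scheme of our section maps isomorphically onto the Gorenstein part of $\mathcal Y$. By Lemma 2.2 it has the expected codimension $n+s-1$. It is therefore Gorenstein and irreducible, with dualizing sheaf
$$D^{2-n}\otimes\omega_{\mathcal Z/H}\otimes D^{-1}.$$

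It is also reduced. Indeed, in the chart of ideals
$$\Bigl(x_1^s+a_1x_1^{s-1}+\dots+a_s,\ \ x_i-\sum_{j<s}b_{ij}x_1^j\quad(i\ge2)\Bigr),$$
it is the linear space $a_1=\dots=a_s=b_{20}=\dots=b_{n0}=0$.

The map $F\mapsto(Z(F),F)$ identifies $Y_s$ with the open subset of $\mathbb P(\mathcal V|_{\mathcal Y})$ where $F$ generates $\mathcal V^*$ as a $\mathcal V$-module. Thus $\dim Y_s=e+s-1=n(s-1)$. Applying this to smaller ranks completes part 1.

On $Y_s$, the generator $F$ gives $\mathcal V(-1)\cong\mathcal V^*$. Hence $D^2\cong\mathcal O(s)$, and $\omega_{\mathcal Z/H}$ restricts to $\mathcal O(-1)$. The relative canonical bundle of $\mathbb P(\mathcal V)$ is $D(-s)$, and part 2 follows. □

**Theorem 3.2.** *Let $(m,s,p)$ be one of*
$$(8,3,29),\qquad(6,4,66),\qquad(4,5,54).$$
*If $n\ge m$, $r\ge s$, and $L$ is $(2r+80)$-very ample, then $\sigma_r$ does not satisfy $N_{r+1,p}$.*

The idea is that $Y_s$ has a canonical bundle so positive that its finite linear sections satisfy a Cayley–Bacharach relation in degree $s$.

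*Proof.* Form $\Lambda$ and $Y_s$ for $\mathbb A^m$. By Proposition 3.1, a general linear section of $Y_s$ of dimension one is a *complete* reduced Gorenstein curve $C$. Since $m$ is even, adjunction gives
$$\omega_C\cong\mathcal O_C(k),\qquad k=\frac{m(s-2)}2-2.$$
In all three cases $k\ge s-1$.

Let $G$ be a general hyperplane section of $C$. Suppose $H^0(\mathcal O_C(s))\to H^0(\mathcal O_G(s))$ were onto. Then $H^1(\mathcal O_C(s-1))\to H^1(\mathcal O_C(s))$ would be injective. By duality, every section of $\mathcal O_C(k-s+1)$ would vanish on $G$. This is impossible, since that bundle is globally generated.

The set $G$ is the intersection of the locus of rank at most $s$ with a general linear space $\Lambda'\subset\Lambda$ of dimension
$$\binom{m+s-1}{m}-1-m(s-1)=p-1.$$
This space contains no point of rank less than $s$. Parametrize an affine chart of $\Lambda'$ containing $G$ by functionals $F_u$, affine linear in $u\in\mathbb A^{p-1}$. By the previous paragraph, some nonzero combination $\alpha$ of the evaluations at points of $G$ kills all polynomials in $u$ of degree at most $s$.

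Embed $\Gamma_0=\operatorname{Spec}R/\mathfrak m^s$ in $X$, where $R$ now has $m$ variables, and trivialize $L$ on it. Put $t=r-s$. Choose further distinct points $y_0,\dots,y_t$ of $X$ and distinct scalars $\tau_0,\dots,\tau_t$. The functionals
$$F_{u,\tau}=F_u+\sum_{i=0}^t(\tau-\tau_i)\operatorname{ev}_{y_i}$$
parametrize an affine chart of a linear space $\Pi$ of dimension $p$. This space lies in the span of $\Gamma=\Gamma_0\cup\{y_0,\dots,y_t\}$.

Suppose $F_{u,\tau}\in\sigma_r$. Then it lies in the span of some $Z\subset X$ of length $r$. The scheme $Z\cup\Gamma$ has length at most $2r+81$, so it imposes independent conditions on $L$. Hence $F_{u,\tau}$ lies in the span of $Z\cap\Gamma$ (compare the Main Lemma of [6]). It follows that
$$\operatorname{rank}F_u+\#\{i:\tau\ne\tau_i\}\le s+t.$$
This forces $u\in G$ and $\tau\in\{\tau_i\}$. Conversely, all such points lie in $\sigma_r$, because $Y_s$ is irreducible and its general point has curvilinear, hence smoothable, $Z(F)$. Thus $G\times\{\tau_i\}$ consists of isolated points of $\sigma_r\cap\Pi$.

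Some nonzero combination $\beta$ of the evaluations at the $\tau_i$ kills all polynomials in $\tau$ of degree less than $t$. Then $\alpha\otimes\beta$ kills all polynomials in $(u,\tau)$ of degree at most $s+t=r$. Lemma 2.1 completes the proof. □

The three cases of Theorem 3.2 cover exactly the pairs with $\lfloor n/2\rfloor(r-2)>r$.

**Example 3.3.** Let $X=v_d(\mathbb P^n)$ with $d$ large. The form $x_0^{d-2}q(x_1,\dots,x_n)$, with $q$ a nonzero quadric, lies in $\sigma_3$ exactly when $q$ is a square. So $v_2(\mathbb P^{n-1})$ is, as a set, a linear section of $\sigma_3$.

Cutting further gives the $2^{n-1}$ points of a complete intersection of quadrics in $\mathbb P^{n-1}$. These fail to impose independent conditions in degree $n-2$. For $n\ge8$ they therefore fail on sextics, which are the cubics of the ambient space. By Lemma 2.1, $N_{4,p}$ fails for $p=\binom n2$.

## 4. Vanishing on the Hilbert Scheme

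Call $(n,s)$ *admissible* if $n\ge2$, $\lfloor n/2\rfloor(s-2)\le s$, and $s\le6$ when $n=3$. Then $(n,k)$ is admissible for every $1\le k\le s$, and Lemma 2.2 applies.

For admissible pairs we have
$$H^q(H,D^k\otimes S^l\mathcal V)=0\qquad(q>0,\ l\ge0,\ \text{and } k\ge3-n\text{ or }k=0).\tag{4.1}$$
For $k\ge3-n$ this is relative Kawamata–Viehweg vanishing on $\mathbb P(\mathcal V)$. That variety has canonical singularities and canonical bundle $D^{3-n}(-s)$, and $D^{k+n-3}(l+s)$ is nef and big over $B_s$. The remaining case, $n=2$ and $k=0$, is Haiman's theorem that the tensor powers of $\mathcal V$ have no higher cohomology [12].

The main result of this section concerns the dual bundle.

**Theorem 4.1.** *If $(n,s)$ is admissible, then $H^q(H,D\otimes S^j\mathcal V^*)=0$ for $q>j$.*

We translate this into a regularity statement and remove the twist by filtering according to rank. Duality then reduces it to a depth estimate. We give the proof first and supply the lemmas afterward.

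*Proof.* Let $W\subset R$ be the polynomials of degree less than $s$. They generate $\mathcal V$. Consider the graded $B_s\otimes\operatorname{Sym}W$-modules
$$U_s=\bigoplus_lH^0(S^l\mathcal V),\qquad K_s=\delta\cdot\bigoplus_lH^0(D^2\otimes S^l\mathcal V)\subset U_s,$$
and put $K_0=\mathbb C$. Since $\delta$ has degree $s$, Lemma 2.4 and (4.1) show that the theorem is equivalent to $\operatorname{reg}K_s\le s$.

Assume inductively that $\operatorname{reg}K_k\le k$ for $k<s$. Lemma 4.2 gives $\operatorname{reg}(U_s/K_s)\le s-1$, and Lemma 4.3 gives $\operatorname{reg}U_s\le s$. Hence $\operatorname{reg}K_s\le s$. □

We keep the inductive hypothesis for the rest of the section.

**Lemma 4.2.** *The module $U_s/K_s$ has a filtration with quotients $K_k\otimes B_{s-k}$, for $0\le k<s$.*

*Proof.* Since $n\ge2$, an element of $U_s$ restricts over the reduced schemes to a symmetric polynomial in the pairs $(t_i,x_i)$. Let $U^{(k)}$ be the ideal of elements which vanish whenever fewer than $k$ of the $t_i$ are nonzero. Then $U^{(0)}=U_s$, and $U^{(s)}=K_s$ by Lemma 2.3. Setting $t_{k+1}=\dots=t_s=0$ defines a map on $U^{(k)}$ with kernel $U^{(k+1)}$. We show that its image is $K_k\otimes B_{s-k}$.

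Write an element of the image as $\sum f_\nu\otimes g_\nu$, with the $g_\nu\in B_{s-k}$ linearly independent. Each $f_\nu$ is a linear combination of specializations at distinct points $x_{k+1},\dots,x_s$, and we may choose these points off any given scheme of length $k$. Hence $f_\nu$ is regular over all of $\operatorname{Hilb}^k$. So $f_\nu\in U_k$, and then $f_\nu\in K_k$ by Lemma 2.3.

Conversely, $K_k$ is generated in degree $k$ by the inductive hypothesis. It therefore suffices to lift $t_1\cdots t_kf\otimes g$, where $f\in B_k$ vanishes on the diagonals and $g\in B_{s-k}$. Consider
$$\Phi=\sum_{|J|=k}t_J\,f(x_J)\,g(x_{J^c}).$$
A power sum over $J^c$ is the total power sum minus the power sum over $J$. So $\Phi$ is a $B_s$-linear combination of polynomials $\sum_Jt_Jf'(x_J)$, with $f'\in B_k$ vanishing on the diagonals. These lie in $U^{(k)}$ by Lemma 2.3. Thus $\Phi$ is the required lift. □

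**Lemma 4.3.** $\operatorname{reg}U_s\le s$.

*Proof.* By Lemma 2.4, we must show that $H^q(D^{-1}\otimes S^l\mathcal V^*)=0$ for $q>l+s$. Cohomology vanishes above degree $e$, so we may assume
$$l\le e-s-1=(n-2)(s-1)-2.\tag{4.2}$$
In particular $n\ge3$ and $s\ge2$.

Let $\mathcal G$ be a bundle on $H$ with no higher cohomology, equivariant for the scaling of $\mathbb A^n$. Grothendieck duality gives
$$H^q(\omega_H\otimes\mathcal G^*)=\operatorname{Ext}^q_{B_s}(H^0(\mathcal G),\omega_{B_s}).$$
Measuring depth at the irrelevant ideal of the Cohen–Macaulay ring $B_s$, we obtain
$$\operatorname{depth}H^0(\mathcal G)=ns-\max\{q:H^q(\omega_H\otimes\mathcal G^*)\ne0\}\ \ge\ n+s-1.\tag{4.3}$$
By (4.1), this applies to $\Omega_l=H^0(D^{3-n}\otimes S^l\mathcal V)$. Our goal becomes
$$\operatorname{depth}\Omega_l\ge ns-s-l.\tag{4.4}$$

Suppose $n=3$. Then $\Omega_l=(U_s)_l$ and $l<s$. By Lemma 4.2, $\Omega_l$ is filtered by the modules $(K_k)_l\otimes B_{s-k}$ with $k\le l$. By (4.3), each nonzero $(K_k)_l$ has depth at least $k$. Therefore
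$$\operatorname{depth}\Omega_l\ge\min_{k\le l}\bigl(k+3(s-k)\bigr)\ge3s-2l\ge2s-l.$$

Suppose $n\ge4$, so that $s\le4$. If $l\le n-2$, the first part of Lemma 4.5 proves (4.4). This covers $s=2$, by (4.2).

If $l\ge n-1$, Lemma 4.4 and (4.3) give $\operatorname{depth}\Omega_l\ge n+s$. The second part of Lemma 4.5 improves this to $2n+s-2$. Finally,
$$ns-s-l\le e\le2n+s-2,$$
where the last inequality holds for $s=3$, and for $s=4$ with $n\le5$. □

**Lemma 4.4.** *Let $(n,s)$ be admissible with $n\ge4$, and assume (4.2). Then $H^e(H,D^{-1}\otimes S^l\mathcal V^*)=0$.*

*Proof.* The functor $H^e$ is right exact. By graded Nakayama, it suffices to prove the vanishing after restriction to $\mathcal Y$. By duality, we must show that $\omega_{\mathcal Y}\otimes D\otimes S^l\mathcal V$ has no nonzero section.

The only associated point of $\omega_{\mathcal Y}$ is the generic curvilinear point. By Proposition 3.1, a nonzero section would therefore give a nonzero section $\theta$ of $D^{2-n}(l-1)$ on $Y_s$. Its square is a section of $\mathcal O(c)$, where
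$$c=2l-2-s(n-2)\le(n-2)(s-2)-6.$$
The boundary of $Y_s$ in its projective closure has codimension at least two. Hence $c\ge0$, and every regular function on $Y_s$ is constant. Among admissible pairs, this leaves only $(n,s,l)=(5,4,7)$, with $c=0$.

In that case $\theta^2$ is a nonzero constant. So $\theta$ vanishes nowhere and spans $H^0(Y_4,D^{-3}(6))$. It is therefore invariant under $SL_5$.

Consider the element of $SL_5$ which exchanges the coordinates $x_1,x_2$ and negates $x_3$. It fixes the functional $F$ given by the coefficient of $x_1x_2$, and $F\in Y_4$. It acts by $-1$ on the generator $1\wedge x_1\wedge x_2\wedge x_1x_2$ of the fiber of $D$ at $F$. Hence $\theta$ vanishes at $F$, a contradiction. □

**Lemma 4.5.** *Let $n\ge4$ and $2\le s\le4$.*

1. *If $l\le n-2$, then $\operatorname{depth}\Omega_l=ns$.*
2. *If $s\in\{3,4\}$ and $\operatorname{depth}\Omega_l\ge n+s$, then $\operatorname{depth}\Omega_l\ge2n+s-2$.*

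*Proof.* Let $P=R^{\otimes s}$ and $M^0=P\otimes\mathbb C[t_1,\dots,t_s]_l$. Let $J_{ij}$ be the ideal of the diagonal $\Delta_{ij}$. Expand an element of $M^0$ in the variables $t_i-t_j$, $t_i+t_j$ and the remaining $t$'s. Let $N_{ij}\subset M^0$ be defined by the condition that, for each $k$, the coefficient of $(t_i-t_j)^k$ lie in $J_{ij}^{k+3-n}$. Nonpositive powers denote $P$.

By normality, $\Omega_l$ can be computed on $H_*$. On the blow-up used in Lemma 2.2, let $\varepsilon$ be a local equation of the exceptional divisor over $\Delta_{ij}$. There $\mathcal V$ has the frame consisting of $t_i+t_j$, $\varepsilon(t_i-t_j)$ and the remaining $t$'s, and $D$ is $\mathcal O(-\Xi)\otimes\operatorname{sgn}$. Hence $\Omega_l$ is the $\operatorname{sgn}^{n-3}$-isotypic part of
$$N=\bigcap_{i<j}N_{ij}.$$

If $l\le n-3$, there are no conditions. If $l=n-2$, the only condition is that the coefficient of $(t_i-t_j)^{n-2}$ vanish on $\Delta_{ij}$. This holds automatically, since the sign character makes that coefficient odd under the transposition $(ij)$. In both cases $\Omega_l$ is a direct summand of $M^0$, which proves part 1.

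For part 2, put $Q_{ij}=M^0/N_{ij}$ and $M^1=\bigoplus Q_{ij}$. When $s=4$, also put $M^2=\bigoplus_\Theta C_\Theta$. Here $\Theta$ runs over the intersections of diagonals of codimension $2n$, and
$$C_\Theta=\operatorname{coker}\Bigl(M^0\to\bigoplus_{\Delta_{ij}\supset\Theta}Q_{ij}\Bigr).$$
We obtain an $\mathfrak S_s$-equivariant complex $M^0\to\dots\to M^{s-2}$ with $H^0=N$.

A finitely generated module supported on a linear subspace, and equivariant under translation by that subspace, is zero or Cohen–Macaulay of the dimension of the subspace. So each nonzero $M^i$ is Cohen–Macaulay of dimension $n(s-i)$. Consequently the local hypercohomology of $M^\bullet$ at the origin vanishes in degrees below $2n+s-2$.

A point off the small diagonal either lies on at most one $\Delta_{ij}$, or lies on exactly one $\Theta$ and only on the diagonals containing that $\Theta$. At such a point the complex is exact in positive degrees. Thus the modules $H^i(M^\bullet)$, for $1\le i\le s-2$, are supported on the small diagonal. By translation invariance, they have local cohomology only in degree $n$.

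It follows that, below degree $2n+s-2$, the local cohomology of $N$ can be nonzero only in degrees $n+2,\dots,n+s-1$. The same is true of its summand $\Omega_l$. The hypothesis excludes these degrees. □

## 5. Linear Syzygies

We now return to a projective variety $X$ and complete the proof of Theorem 1.3.

**Theorem 5.1.** *Let $(n,r)$ be admissible and fix $p\ge0$. For sufficiently positive $L$, the ring $S/I_r$ is normal and $\sigma_r$ satisfies $N_{r+1,p}$.*

*Proof.* Fix $1\le s\le r$, and let $E$ and $A$ be as in Section 2. For sufficiently positive $L$, the map $H^0(L)\otimes\mathcal O\to E$ is surjective. Call its kernel $M$.

Locally over $X^{(s)}$ we have $E\cong\mathcal O^{[s]}$ and $A\cong(\det\mathcal O^{[s]})^2$. The statements (4.1) and Theorem 4.1 are étale local on the symmetric product. Hence Lemma 2.4, with $c=0$, gives
$$R^qh_*\bigl(A\otimes\textstyle\bigwedge^lM\bigr)=0\qquad(q>0,\ l\ge0).\tag{5.1}$$

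We next show that, for sufficiently positive $L$,
$$H^q\bigl(X^{[s]},A\otimes\textstyle\bigwedge^lM\bigr)=0\qquad(q>0,\ l\le p+ns).\tag{5.2}$$
Let $\mathcal I$ be the universal ideal on $X^{[s]}\times X$. On $X^{[s]}\times X^l$ put
$$\mathcal J=(\det\mathcal O^{[s]})^2\otimes\operatorname{pr}_1^*\mathcal I\otimes\dots\otimes\operatorname{pr}_l^*\mathcal I.$$
The sheaves $\mathcal F^q=R^q(h\times1)_*\mathcal J$ on $X^{(s)}\times X^l$ do not depend on $L$.

Write $\mathbf L=L^{(s)}\boxtimes L^{\boxtimes l}$. By Fujita's vanishing theorem, for sufficiently positive $L$:

- each $\mathcal F^q\otimes\mathbf L$ has no higher cohomology and no higher direct images on $X^{(s)}$;
- $I_Z\otimes L$ has no higher cohomology for any $Z\in X^{[s]}$.

Since $\mathcal I$ is flat over $X^{[s]}$, the second statement and the Künneth formula show that the derived direct image of $\mathcal J\otimes\mathbf L$ on $X^{[s]}$ is $A\otimes M^{\otimes l}$. By the first statement, $R^qh_*(A\otimes M^{\otimes l})$ is then the direct image of $\mathcal F^q\otimes\mathbf L$, and it has no higher cohomology. The Leray spectral sequence gives
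$$H^q(A\otimes M^{\otimes l})=H^0\bigl(X^{(s)},R^qh_*(A\otimes M^{\otimes l})\bigr).$$
Passing to the summand $\bigwedge^lM$ and using (5.1) proves (5.2).

We now apply the Kempf–Weyman technique [15]. Consider the complex of graded $S$-modules $N^\bullet=R\Gamma(A\otimes\operatorname{Sym}E)$, which has finitely generated cohomology. By (2.1), the degree $l$ part of $N^\bullet\otimes^{\mathbf L}_S\mathbb C$ has cohomology $H^q(A\otimes\bigwedge^lM)$ in position $q-l$.

By (5.2), nothing occurs in a positive position. Graded Nakayama shows that $N^\bullet$ is a single module $N=\bigoplus_lH^0(A\otimes S^lE)$. Again by (5.2),
$$\operatorname{Tor}_i^S(N,\mathbb C)_j=0\qquad(i\le p,\ j>i).\tag{5.3}$$
In particular, $N$ is generated by $H^0(A)$.

Set $I_0=S_+$. Pull forms back to the total space of $E^*$, whose image is the cone over $\sigma_s$. By Lemma 2.3(1), this embeds $I_{s-1}/I_s$ in $\delta N$. By parts 2 and 3 of the same lemma, the image contains $\delta H^0(A)$. Therefore
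$$I_{s-1}/I_s=\delta N\cong N(-s).\tag{5.4}$$
The filtration $S\supset I_0\supset\dots\supset I_r$, together with (5.3) and (5.4), now gives $\operatorname{Tor}_i^S(S/I_r,\mathbb C)_j=0$ for $i\le p$ and $j>i+r$.

For normality, we show by induction on $s$ that $S$ surjects onto the normal ring $\widetilde S_s=\bigoplus_lH^0(X^{[s]},S^lE)$, starting from $\widetilde S_0=\mathbb C$. Take $f\in\widetilde S_s$ and set $t_s=0$. The result is independent of $x_s$, because $X$ is projective of dimension at least two. Choosing $x_s$ off any given scheme of length $s-1$ shows that it lies in $\widetilde S_{s-1}$.

After subtracting an element of $S$, we may therefore assume that $f$ vanishes when $t_s=0$. Then $f\in\delta N$ by Lemma 2.3, and $f$ comes from $S$ by (5.4). □

Theorems 3.2 and 5.1 together prove Theorem 1.3.

For threefolds, the bound $r\le6$ enters only through Lemma 2.2. The proof applies to any $r$ for which the conclusions of that lemma hold for all $s\le r$. This cannot be every $r$, since $\operatorname{Hilb}^s(\mathbb A^3)$ is eventually reducible [4]. The method of Section 3 meets a different obstacle. For odd $n$, the canonical bundle of $Y_s$ involves an odd power of $D$, and Lemma 4.4 shows that this square root of $\mathcal O(s)$ can prevent the expected sections from existing. An answer to Question 1.4 seems to require control of the larger components of the punctual Hilbert scheme.
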